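\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,esint,hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\e}{\epsilon}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\D}{\nabla}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{trace}}
\newcommand{\osc}{\operatorname*{osc}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Krylov--Safonov theorem under bounded Ricci curvature]{The Krylov--Safonov theorem on noncollapsed manifolds with bounded Ricci curvature}
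\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Harnack inequality, the ABP estimate, and H\"older and $W^{2,\ve}$-estimates for uniformly elliptic equations in nondivergence form on noncollapsed Riemannian manifolds with bounded Ricci curvature. The ellipticity ratio is arbitrary, and no bound on sectional curvature is assumed. In particular, the Liouville theorem holds for such equations on every Ricci-flat manifold with Euclidean volume growth.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns a priori estimates for uniformly elliptic equations
\begin{equation}\label{eq-main}
F(D^2u,x)=f\quad\mbox{in $B_{2R}(x_0)\subset M$}
\end{equation}
on a complete Riemannian manifold $M$, where $F(0,x)=0$ and no continuity in $x$ is assumed. The model case is $\tr(A(x)D^2u)=f$ with measurable coefficients $\lambda{\bf I}\le A\le\Lambda{\bf I}$. For the Laplacian and for operators in divergence form, a lower bound on Ricci curvature implies the Harnack inequality \cite{Y,Gr,SC}. In nondivergence form the corresponding Euclidean result is the theorem of Krylov and Safonov \cite{KS}. Cabr\'e \cite{Ca} extended it to manifolds of nonnegative sectional curvature by means of an Aleksandrov--Bakelman--Pucci (ABP) estimate. Seick Kim \cite{K} replaced this hypothesis by differential inequalities for distance functions, and Wang and Zhang \cite{WZ} allowed a negative lower bound on sectional curvature. Parabolic versions are found in \cite{KKL,KL}; see also the recent work \cite{JL}. Soojung Kim \cite{K1} proved the $W^{2,\ve}$-estimate of Lin \cite{L} and Caffarelli \cite[Chapter 7]{CC}, again under a lower bound on sectional curvature.

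These Harnack inequalities rely on test functions built from distance functions. When $\lambda<\Lambda$, the operator sees the individual eigenvalues of their Hessians, while Ricci curvature controls only the sum. The weakest curvature hypothesis used so far is a lower bound for Pucci's operator applied to the Jacobi operator $R(\cdot,e)e$; see \cite{K,K2}. On an Einstein manifold with $\lambda<\Lambda$, this amounts to a bound on the full curvature tensor, and its scale invariant form excludes every nonflat Ricci-flat metric. To our knowledge, no Harnack inequality for general $\lambda,\Lambda$ was available with constants independent of sectional curvature, even for Einstein metrics.

In this paper we obtain the Krylov--Safonov theory under the assumptions
\begin{equation}\label{eq-geom}
|\Ric|\le\kappa R^{-2}\quad\mbox{on $M$},\qquad \vol(B_R(x_0))\ge vR^n,
\end{equation}
where $\kappa\ge0$ and $v>0$. Such manifolds can degenerate to singular spaces. Near a point $x$, the Euclidean theory applies only below the harmonic radius $\rho(x)$, which has no uniform lower bound, and Hessians of test functions carry errors of order $1/\rho$. Our main step, Theorem \ref{thm-barrier}, is to construct on balls of uniform size a uniformly bounded function $\Phi$ with
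$$\cM^-(D^2\Phi)\ge\rho^{-1-\gamma},\qquad\gamma=\frac{\lambda}{2\Lambda},$$
where $\cM^-$ is Pucci's minimal operator. This barrier absorbs all such errors, for all operators at once.

The construction is by induction on the volume ratio. If the barrier fails to exist at a critical ratio, then a blow-up produces nonnegative approximate supersolutions which grow at least like $\rho^{1-\gamma}$. A blow-down carries them to a metric cone $\R^k\times C(Y)$. Away from the axis $\R^k$ the volume ratio is above the critical one, so the induction hypothesis lets us use the maximum principle across the singularities there. Since the axis has codimension at least two, a suitable sublinear power of the distance to the axis is a subsolution, and it rules out this growth. The geometric input is the structure theory of Anderson, Cheeger and Colding. Induction on density is familiar from geometric measure theory, and the use of compactness and of the connectedness of the regular set in a Harnack inequality goes back to Bombieri and Giusti \cite{BG}.

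Solutions of \eqref{eq-main} belong to the class $\cS^*(f)$ of Definition \ref{def-class}. We write $\fint_Qu:=\frac1{\vol(Q)}\int_Qu$.

\begin{thm}[Harnack inequality]\label{thm-harnack}
Let $M$ be a complete Riemannian manifold of dimension $n\ge2$ satisfying \eqref{eq-geom}, and let $0<\lambda\le\Lambda$. There exist $p>0$ and $C>0$, depending only on $n,\lambda,\Lambda,\kappa$ and $v$, such that the following hold for $f\in L^n(B_{2R}(x_0))$ and $u\ge0$ in $B_{2R}(x_0)$.
\begin{enumerate}[(i)]
\item If $u\in\overline\cS(f)$ in $B_{2R}(x_0)$, then
$$\Big(\fint_{B_R(x_0)}u^p\Big)^{1/p}\le C\Big\{\inf_{B_R(x_0)}u+R\|f\|_{L^n(B_{2R}(x_0))}\Big\}.$$
\item If $u\in\cS^*(f)$ in $B_{2R}(x_0)$, then
$$\sup_{B_R(x_0)}u\le C\Big\{\inf_{B_R(x_0)}u+R\|f\|_{L^n(B_{2R}(x_0))}\Big\}.$$
\end{enumerate}
\end{thm}

\begin{thm}[ABP, H\"older and $W^{2,\ve}$-estimates]\label{thm-reg}
Let $M$ be as in Theorem \ref{thm-harnack}. There exist $\alpha>0$ and $C>0$ depending only on $n,\lambda,\Lambda,\kappa,v$, and $\ve>0$ depending only on $n,\lambda,\Lambda$, such that the following hold.
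\begin{enumerate}[(i)]
\item Assume that $M\ne B_{2R}(x_0)$. If $\Omega\subset B_R(x_0)$ is open and $u\in C(\overline\Omega)$ belongs to $\underline\cS(f)$ in $\Omega$, then
$$\sup_\Omega u\le\sup_{\p\Omega}u+CR\|f\|_{L^n(\Omega)}.$$
\item If $u\in\cS^*(f)$ in $B_{2R}(x_0)$, then
\begin{multline*}
R^\alpha[u]_{C^\alpha(B_R(x_0))}+\Big(\fint_{B_R(x_0)}|R\D u|^\ve+|R^2D^2u|^\ve\Big)^{1/\ve}\\
\le C\big\{\|u\|_{L^\infty(B_{2R}(x_0))}+R\|f\|_{L^n(B_{2R}(x_0))}\big\}.
\end{multline*}
\end{enumerate}
\end{thm}

On a Ricci-flat manifold with Euclidean volume growth, \eqref{eq-geom} holds for all $R$ with $\kappa=0$ and a fixed $v$. Applying Theorem \ref{thm-harnack} to $u-\inf u$ and letting $R\to\infty$ gives the following.

\begin{cor}[Liouville theorem]
Let $M$ be complete and Ricci-flat with Euclidean volume growth. For any $0<\lambda\le\Lambda$, every $u\in\cS^*(0)$ on $M$ which is bounded from below is constant.
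\end{cor}

This applies, for instance, to the Calabi--Yau metrics on $\mathbb C^m$ of \cite{Li,Sz}, whose tangent cones at infinity have nonisolated singularities. The volume assumption in Theorem \ref{thm-harnack} (i) cannot be dropped, even for Ricci-flat metrics; see Remark \ref{rmk-collapse}. Our results complement those of \cite{Ca,WZ,K1}, which need neither an upper curvature bound nor a volume bound. Our constants come from compactness and are not explicit. The $W^{2,\ve}$-estimate is the easiest part, and could also be deduced from the volume estimates of Cheeger and Naber \cite{ChN1}. The barrier is needed for the pointwise estimates.

\section{Preliminaries}

All manifolds below are smooth, complete, connected and of dimension $n\ge2$. We write $|E|$ for the volume of a set, $\one_E$ for its characteristic function, and
$$\Theta(x,r):=\frac{|B_r(x)|}{\omega_nr^n}$$
for the volume ratio, where $\omega_n$ is the volume of the Euclidean unit ball. To apply a statement \emph{at scale $r$} means to apply it to the metric $r^{-2}g$.

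For a symmetric $2$-tensor $S$ with eigenvalues $e_i$, Pucci's operators are
$$\cM^-(S):=\lambda\sum_{e_i>0}e_i+\Lambda\sum_{e_i<0}e_i,\qquad\cM^+(S):=-\cM^-(-S).$$
They are monotone and positively homogeneous. Moreover, $\cM^-(S)\le\lambda\tr S$ and $\cM^-(S+T)\ge\cM^-(S)+\cM^-(T)$.

\begin{definition}\label{def-class}
A $C^2$ function $u$ belongs to $\overline\cS(f)$ if $\cM^-(D^2u)\le f$ a.e., and to $\underline\cS(f)$ if $\cM^+(D^2u)\ge f$ a.e. We set $\cS^*(f):=\overline\cS(|f|)\cap\underline\cS(-|f|)$.
\end{definition}

We fix a smooth convex function $\chi:\R\to[0,\infty)$ with $\chi=0$ on $(-\infty,1]$ and $\chi'=1$ on $[2,\infty)$. Then $0\le\chi'\le1$, $s-2\le\chi(s)\le(s-1)^+$, and
\begin{equation}\label{eq-chain}
\cM^\pm\big(D^2\chi(u)\big)\ge\chi'(u)\,\cM^\pm(D^2u).
\end{equation}

We shall use the classical solvability of Bellman equations.

\begin{lemma}\label{lem-dirichlet}
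Let $\Omega\subset M$ be a bounded, connected, smooth domain with $\p\Omega\ne\emptyset$, and let $f\ge0$ be smooth on $\overline\Omega$. There is a nonnegative $w\in C^2(\Omega)\cap C(\overline\Omega)$ such that $\cM^+(D^2w)=-f$ in $\Omega$ and $w=0$ on $\p\Omega$.
\end{lemma}

Indeed, in coordinates this is a uniformly elliptic Bellman equation with smooth coefficients and no zeroth order term, so the Evans--Krylov theory solves it locally \cite[Chapter 17]{GT}. Perron's method then gives the solution in $\Omega$. A global bound is provided by a multiple of $e^{\mu h}$, where $h$ is a smooth function without critical points in $\overline\Omega$ and $\mu$ is large.

\begin{definition}[Harmonic radius]
Let $\rho(x)$ be the supremum of all $r>0$ such that $|\Ric|\le r^{-2}$ on $B_r(x)$ and there is a harmonic coordinate chart $\varphi:B_r(x)\to\R^n$ in which
$$\tfrac14{\bf I}\le(g_{ij})\le4{\bf I},\qquad|\p_kg_{ij}|\le r^{-1}.$$
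For $t>0$ we set $\rho_t:=\min\{\rho,t\}$.
\end{definition}

The function $\rho$ is positive and scales like a distance. It is $1$-Lipschitz, unless it is identically infinite. Below the scale $\rho$ we have the Euclidean estimates.

\begin{lemma}\label{lem-local}
Let $0<r\le\rho(z)/100$, and write $B_t=B_t(z)$. There are $p_0,\ve\in(0,1/2]$ and $C>0$, depending only on $n,\lambda,\Lambda$, such that the following hold.
\begin{enumerate}[(i)]
\item If $u\in\overline\cS(f)$ and $u\ge0$ in $B_{10r}$, then
$$\Big(\fint_{B_r}u^{p_0}\Big)^{1/p_0}\le C\Big\{\inf_{B_r}u+r\|f\|_{L^n(B_{10r})}\Big\}.$$
\item If $f\ge0$ is smooth, then there is $w\in C^2(B_{2r})$ with $\cM^-(D^2w)=f$ and $0\le w\le Cr\|f\|_{L^n(B_{10r})}$.
\item If $u\in\cS^*(f)$ in $B_{10r}$, then
$$\Big(\fint_{B_r}|r\D u|^\ve+|r^2D^2u|^\ve\Big)^{1/\ve}\le C\Big\{\sup_{B_{10r}}|u|+r\|f\|_{L^n(B_{10r})}\Big\}.$$
\item If $\Delta b$ is a constant $a$ and $|\D b|\le G$ in $B_{10r}$, then, in the harmonic chart,
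$$\sup_{B_r}|D^2b|+r^{1/2}[D^2b]_{C^{1/2}(B_r)}\le C(|a|+G/r).$$
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $r=1$. Let $E_t$ be the Euclidean ball of radius $t$ about $\varphi(z)$. For $t\le40$ it lies in the image of $\varphi$, and $B_{t/2}\subset\varphi^{-1}(E_t)\subset B_{2t}$. The Christoffel symbols are bounded, so our inequalities become linear uniformly elliptic inequalities with measurable coefficients and bounded drift. Thus (i) is \cite[Theorem 9.22]{GT}.

For (ii), let $w'$ be given by Lemma \ref{lem-dirichlet} in $\varphi^{-1}(E_4)$. We bound it by the ABP estimate \cite[Theorem 9.1]{GT} and put $w=\sup w'-w'$.

For (iii), normalize the quantity in braces to be $1$. We have $|a^{ij}\p_{ij}u|\le|f|+C|\p u|$ for some uniformly elliptic $a^{ij}$, and hence $a^{ij}\p_{ij}e^{\pm u}\ge-C(1+|f|)$. The one-sided $W^{2,\ve}$-estimate \cite[Lemma 7.8]{CC}, applied to $-e^{\pm u}$, gives a function $T\ge0$ with $\int_{E_2}T^\ve\le C$ and
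$$\pm\p^2u+\p u\otimes\p u\le T\,{\bf I}\quad\mbox{a.e. in $E_2$}.$$
Adding the two inequalities gives $|\p u|^2\le T$. Then $|\p^2u|\le CT$, and (iii) follows.

Finally, the equation $g^{kl}\p_{kl}g_{ij}=-2\Ric_{ij}+Q(g,\p g)$, with $Q$ quadratic in $\p g$, bounds $g_{ij}$ in $C^{1,1/2}(E_5)$. So (iv) follows from Schauder estimates.
\end{proof}

\begin{lemma}[Covering and cut-off functions]\label{lem-cover}
Let $t>0$. There are points $z_i\in M$ and radii $r_i=\rho_t(z_i)/100$ such that the balls $B_{r_i}(z_i)$ cover $M$ and the balls $B_{10r_i}(z_i)$ overlap at most $C(n)$ times. There are functions $\zeta_i\in C_c^\infty(B_{2r_i}(z_i))$ with $0\le\zeta_i\le1$, $\zeta_i=1$ on $B_{r_i}(z_i)$ and $r_i|\D\zeta_i|+r_i^2|D^2\zeta_i|\le C(n)$.

Moreover, for each $x\in M$ there is $\phi\in C_c^\infty(B_t(x))$ such that
\begin{equation}\label{eq-cutoff}
0\le\phi\le1,\qquad\phi=1\ \mbox{ on $B_{t/2}(x)$},\qquad|D^2\phi|\le\frac{C(n)}{t\rho_t}.
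\end{equation}
\end{lemma}

\begin{proof}
Choose a maximal family for which the balls $B_{r_i/3}(z_i)$ are disjoint. Since $\rho_t$ is $1$-Lipschitz, the balls $B_{r_i}(z_i)$ cover $M$, and $90r_i\le\rho_t\le110r_i$ on $B_{10r_i}(z_i)$. The overlap is bounded by counting volume in a chart, and $\zeta_i$ is obtained by mollifying in a chart. The function
$$\tilde d:=\sum_id(x,z_i)\zeta_i\Big/\sum_i\zeta_i$$
satisfies $|\tilde d-d(x,\cdot)|\le t/50$, $|\D\tilde d|\le C$ and $|D^2\tilde d|\le C/\rho_t$. We take $\phi$ to be a fixed function of $\tilde d/t$.
\end{proof}

The next theorem collects the results on limit spaces that we need.

\begin{thm}[Anderson, Cheeger--Colding]\label{thm-limit}
Let $(M_j,x_j)$ satisfy $|\Ric|\le\kappa$ and $|B_1(x_j)|\ge v>0$. A subsequence converges in the pointed Gromov--Hausdorff sense to a space $(X,o)$ with the following properties.
\begin{enumerate}[(i)]
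\item If $z_j\to z\in X$, then $\Theta(z_j,r)\to\Theta_X(z,r):=\mathcal H^n(B_r(z))/(\omega_nr^n)$. The function $\Theta_X$ is continuous.
\item The singular set $\Sigma\subset X$ is closed and has Hausdorff dimension at most $n-2$. If $z_j\to z$, then $\rho(z_j)\to0$ when $z\in\Sigma$, and $\liminf\rho(z_j)>0$ otherwise.
\item Any two points of $X\setminus\Sigma$ are joined by curves in $X\setminus\Sigma$ whose lengths are arbitrarily close to their distance.
\item Assume in addition that $\sup_{M_j}|\Ric|\to0$. Then $\Theta_X(z,r)$ is nonincreasing in $r$, and its limit $\Theta_X(\infty)$ as $r\to\infty$ is independent of $z$. If $\Theta_X(o,\cdot)$ is constant, then $X$ is a metric cone with vertex $o$. In that case it splits isometrically as $\R^k\times C(Y)$ in such a way that the axis $V:=\R^k\times\{\mbox{vertex}\}$ is exactly the set of $z$ for which $\Theta_X(z,\cdot)$ is constant.
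\item If $X$ is a cone as in {\rm(iv)} and $z_j\to z\in V$, then there are smooth functions $b_j$ on $B_4(z_j)$ with $\Delta b_j=2n$, $|\D b_j|\le C$ and
$$\sup_{B_4(z_j)}|b_j-d(z_j,\cdot)^2|\to0,\qquad\int_{B_4(z_j)}|D^2b_j-2g|^2\to0.$$
\end{enumerate}
\end{thm}

For (i) and (ii), see \cite{An,Co,ChC1} and the summary in \cite[Section 2]{ChN2}. For (iii), see \cite[Section 3]{ChC2} or \cite{CoN}. For (iv) and (v), see \cite{ChC0,Ch,CJN}; the description of $V$ is the cone-splitting principle, see \cite{ChN1}. Two uniform statements follow by compactness.

\begin{lemma}\label{lem-geom}
Assume that $|\Ric|\le\kappa$ and $|B_1(x)|\ge v$.
\begin{enumerate}[(i)]
\item There are $c=c(n,\kappa,v)\in(0,1/4)$ and $z\in B_{1/2}(x)$ with $\rho(z)\ge2c$.
\item For $s\in(0,1)$ there is $s'=s'(n,\kappa,v,s)\in(0,s]$ such that any two points of $B_1(x)\cap\{\rho\ge s\}$ are joined by a curve of length at most $3$ in $\{\rho\ge s'\}$.
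\end{enumerate}
\end{lemma}

\begin{proof}
If (i) failed, some limit space would contain a ball inside $\Sigma$. If (ii) failed, we would have pairs of points in manifolds $M_j$ which cannot be so joined in $\{\rho\ge1/j\}$. Their limits lie in $X\setminus\Sigma$ and are joined there by a curve of length less than $5/2$. For large $j$, a fine piecewise geodesic approximation of this curve in $M_j$ has length at most $3$. By Theorem \ref{thm-limit} (ii), $\rho$ is bounded from below along it independently of $j$, a contradiction.
\end{proof}

\section{Uniform estimates for elliptic operators}

\subsection{Lower bounds for supersolutions}

We first propagate lower bounds inside the region where $\rho$ is not small.

\begin{lemma}\label{lem-chain}
Assume that $|\Ric|\le\kappa$ and $|B_1(x)|\ge v$. Let $s\in(0,1)$, and let $s'$ be as in Lemma \ref{lem-geom}. If $u\in\overline\cS(f)$ and $u\ge0$ in $B_3(x)$, then for $z,z'\in B_1(x)\cap\{\rho\ge s\}$,
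$$\inf_{B_s(z)}u\le C\big\{u(z')+\|f\|_{L^n(B_3(x)\cap\{\rho\ge s'/2\})}\big\},$$
where $C$ depends only on $n,\lambda,\Lambda,\kappa,v$ and $s$.
\end{lemma}

\begin{proof}
Let $r=s'/100$. On the curve of Lemma \ref{lem-geom} (ii), choose a bounded number of points $z=z_0,\dots,z_m=z'$ with $d(z_l,z_{l+1})\le r$. Each ball $B_{10r}(z_l)$ lies in $B_3(x)\cap\{\rho\ge s'/2\}$. Since $B_r(z_l)\cap B_r(z_{l+1})$ contains a ball of radius $r/2$, Lemma \ref{lem-local} (i) gives
$$\inf_{B_r(z_l)}u\le C\Big\{\inf_{B_r(z_{l+1})}u+r\|f\|_{L^n(B_{10r}(z_{l+1}))}\Big\}.$$
The lemma follows by iteration.
\end{proof}

To reach the remaining points we need barriers. From now on $\gamma:=\lambda/(2\Lambda)$.

\begin{definition}[Barrier]
An \emph{$N$-barrier} on $B_t(x)$ is a function $\Phi\in C^2(B_t(x))$ such that
$$0\le\Phi\le Nt^{1-\gamma},\qquad\cM^-(D^2\Phi)\ge\rho_t^{-1-\gamma}.$$
\end{definition}

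The existence of an $N$-barrier is invariant under scaling of the metric.

\begin{lemma}\label{lem-use}
Assume that $B_t(x)$ carries an $N$-barrier. There are $s\in(0,1)$ and $C>0$, depending only on $n,\lambda,\Lambda$ and $N$, such that the following hold.
\begin{enumerate}[(i)]
\item Let $u\in C^2(B_t(x))$ satisfy $u\ge0$ and $\cM^-(D^2u)\le(8N)^{-1}t^{\gamma-1}\rho^{-1-\gamma}$. If $u\ge1$ on $B_t(x)\cap\{\rho\ge st\}$, then $u(x)\ge1/4$.
\item There is $\Psi\in C_c^2(B_t(x))$ with $0\le\Psi\le Ct^{1-\gamma}$ and
$$\cM^-(D^2\Psi)\ge\rho_t^{-1-\gamma}\one_{B_{t/2}(x)}-Ct^{-1-\gamma}\quad\mbox{in $M$}.$$
\item $\displaystyle\int_{B_{t/2}(x)}\rho_t^{-1-\gamma}\le Ct^{-1-\gamma}|B_t(x)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We take $t=1$. Let $\Phi$ be the barrier and let $\phi$ be as in \eqref{eq-cutoff}.

(i) Put $\psi:=\frac12\phi+\frac1{4N}(\Phi-N)$. Then $\psi\le1/2$, $\psi(x)\ge1/4$, and $\psi\le0$ where $\phi=0$. If $s$ is small, then
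$$\cM^-(D^2\psi)\ge\frac1{4N}\rho^{-1-\gamma}-\frac C\rho>\frac1{8N}\rho^{-1-\gamma}\quad\mbox{on $B_1(x)\cap\{\rho<s\}$}.$$
If $u(x)<1/4$, then $u-\psi$ attains a negative interior minimum, necessarily at a point where $\rho<s$. There $D^2u\ge D^2\psi$, which contradicts the inequality for $u$.

(ii) Put $\Psi:=2N\chi(\Phi/N+2\phi)$. It vanishes where $\phi=0$. The factor $\chi'=\chi'(\Phi/N+2\phi)$ equals $1$ on $B_{1/2}(x)$. By \eqref{eq-chain} and Young's inequality,
$$\cM^-(D^2\Psi)\ge2\chi'\cdot\big(\rho_1^{-1-\gamma}-CN\rho_1^{-1}\big)\ge\chi'\cdot\big(\rho_1^{-1-\gamma}-C'\big).$$

(iii) Integrate $\lambda\Delta\Psi\ge\cM^-(D^2\Psi)$ over $B_1(x)$.
\end{proof}

\subsection{Construction of the barrier}

\begin{definition}
A number $\theta>0$ is \emph{admissible} if there are $\delta\in(0,1)$ and $N>0$ such that $B_1(x)$ carries an $N$-barrier whenever $x$ is a point of an $n$-manifold with
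$$|\Ric|\le\delta^4,\qquad\Theta(x,1/\delta)\ge\theta.$$
Let $\theta_*$ be the infimum of the admissible numbers.
\end{definition}

By Bishop's inequality, every $\theta>1$ is vacuously admissible. Hence $\theta_*\le1$, and every $\theta>\theta_*$ is admissible. Our goal is to show that $\theta_*=0$. The main ingredient is a lower bound for supersolutions near cones of density at least $\theta_*$. Set
$$\sigma:=1-\tfrac32\gamma,\qquad\mbox{so that}\qquad\lambda-\Lambda(1-\sigma)=\lambda/4.$$
On a cone, $d_o$ and $d_V$ denote the distances to the vertex $o$ and to the axis $V$.

\begin{lemma}\label{lem-cone}
Assume that $\theta_*>0$. Let $(X,o)$ be a cone as in Theorem \ref{thm-limit} {\rm(iv)} with $o\in\Sigma$ and $\Theta_X(\infty)\ge\theta_*$. Let $c\in(0,1)$ and $\eta:=c^\sigma\lambda/(8n\Lambda)$. There is $c_X>0$, depending only on $X,c,n,\lambda$ and $\Lambda$, with the following property.

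Let $(M_j,x_j)\to(X,o)$ with $\sup_{M_j}|\Ric|\to0$, and let $u_j\in C^2(M_j)$ satisfy
$$u_j\ge0,\qquad\cM^-(D^2u_j)\le\e_j\rho^{-1-\gamma},\qquad\e_j\to0.$$
Assume that $u_j\ge1$ on a ball $B_c(p_j)$, where $p_j\in B_1(x_j)$ and $\rho(p_j)\ge c$. If $z_j\to z\in B_1(o)\setminus V$, then
$$\liminf_{j\to\infty}u_j(z_j)\ge c_X\big\{d_V(z)^\sigma-\eta\,d_o(z)^\sigma\big\}.$$
\end{lemma}

\begin{proof}
Write $X=\R^k\times C(Y)$ with $o$ at the origin. By translation invariance, $V\subset\Sigma$, so $k\le n-2$. Since $\rho(x_j)\to0$, we may assume that $\rho\le2$ on $\overline B_1(x_j)$.

Let $b_j$ and $b_j^1,\dots,b_j^k$ be the functions of Theorem \ref{thm-limit} (v) associated with $o$ and with the unit coordinate vectors of $V$. On $B_2(x_j)$ define
$$h_j^l:=\tfrac12(b_j-b_j^l+1),\qquad q_j:=b_j-\sum_{l=1}^k(h_j^l)^2.$$
Then $b_j$, $h_j^l$ and $q_j$ converge uniformly to $d_o^2$, to the $l$-th coordinate $\xi^l$ of $\R^k$, and to $d_V^2$, respectively. For $\tau>0$ set
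$$K_j(\tau):=\overline B_1(x_j)\cap\{q_j\ge\tau\},\qquad\psi_j:=q_j^{\sigma/2}-\eta\,b_j^{\sigma/2}\quad\mbox{on $\{q_j>0\}$}.$$

\emph{Step 1. For $\tau,\e>0$ and large $j$,}
\begin{equation}\label{eq-psi}
\cM^-(D^2\psi_j)\ge\frac{\sigma\lambda}{16}-\e\rho^{-1-\gamma}\quad\mbox{on $K_j(\tau)$}.
\end{equation}
By Lemma \ref{lem-local} (iv), $|D^2\psi_j|\le C_\tau/\rho$ on $K_j(\tau)$. Thus \eqref{eq-psi} holds where $\rho<s$, for some $s>0$ independent of $j$. It remains to consider points $y_j\in K_j(\tau)$ with $\rho(y_j)\ge s$, and we may assume that $y_j\to y$.

Near $y_j$, the Hessians of $b_j$ and $b_j^l$ are uniformly H\"older continuous. The $L^2$ convergence in Theorem \ref{thm-limit} (v) therefore gives $|D^2b_j-2g|\to0$ and $|D^2h_j^l|\to0$ at $y_j$. Hence
$$D^2q_j=2g-2\sum_ldh_j^l\otimes dh_j^l+o(1)\quad\mbox{at $y_j$}.$$
Let $f_j=a_0q_j+\sum_la_lh_j^l$ with fixed coefficients. Taylor's formula along geodesics gives
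$$\sup_{B_t(y_j)}|f_j-f_j(y_j)|=t|\D f_j(y_j)|+O(t^2)\quad\mbox{as $t\to0$, uniformly in $j$}.$$
So $|\D f_j(y_j)|$ converges to the pointwise Lipschitz constant of $a_0d_V^2+\sum_la_l\xi^l$ at $y$, which is $(4a_0^2d_V(y)^2+\sum_la_l^2)^{1/2}$. This means that the vectors $\D q_j/(2\sqrt{q_j})$, $\D h_j^1,\dots,\D h_j^k$ are asymptotically orthonormal at $y_j$. In the same way, $|\D b_j|^2/(4b_j)\to1$ at $y_j$.

Consequently, the eigenvalues of $D^2q_j^{\sigma/2}$ and $D^2b_j^{\sigma/2}$ at $y_j$ converge to
$$\sigma d_V(y)^{\sigma-2}(\sigma-1,\underbrace{1,\dots,1}_{n-k-1},\underbrace{0,\dots,0}_{k})\quad\mbox{and}\quad\sigma d_o(y)^{\sigma-2}(\sigma-1,1,\dots,1),$$
respectively. Since $n-k-1\ge1$ and $d_V(y)\le d_o(y)\le1$, we obtain
$$\liminf_{j\to\infty}\cM^-(D^2\psi_j)(y_j)\ge\sigma d_V(y)^{\sigma-2}\Big(\frac\lambda4-\eta n\Lambda\Big)\ge\frac{\sigma\lambda}8.$$
This proves \eqref{eq-psi}.

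\emph{Step 2. For $\tau>0$ there are $t\in(0,1)$ and $N$, depending only on $X,\tau,n,\lambda,\Lambda$, such that for large $j$ every ball $B_t(y)$ with $y\in K_j(\tau)$ carries an $N$-barrier.}

For $y\in X\setminus V$, the function $\Theta_X(y,\cdot)$ is nonincreasing and nonconstant, and its limit at infinity is at least $\theta_*$. The open sets $\{\Theta_X(\cdot,1/m)>\theta_*+1/m\}$ therefore increase with $m$ and cover $X\setminus V$. One of them contains the compact set $\{d_o\le1,\ d_V^2\ge\tau\}$. By volume convergence, for this $m$ and large $j$ we have $\Theta(\cdot,1/m)\ge\theta_*+1/m$ on $K_j(\tau)$. The number $\theta_*+1/m$ is admissible, say with constants $\delta$ and $N$. The claim follows at scale $t=\delta/m$.

\emph{Step 3. Let $\tau_0:=\eta^{2/\sigma}/2$. There is $c_1\in(0,1)$, depending only on $X,c,n,\lambda,\Lambda$, such that $u_j\ge c_1$ on $K_j(\tau_0)$ for large $j$.}

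Take $t$ and $N$ from Step 2 with $\tau=\tau_0$, and take $s$ from Lemma \ref{lem-use}. We apply Lemma \ref{lem-chain} at scale $2$, with $z=p_j$. The source term in that lemma tends to zero, because it involves only points where $\rho$ is bounded from below. Hence, for a constant $c_1$ as claimed and large $j$,
$$u_j\ge4c_1\quad\mbox{on $B_2(x_j)\cap\{\rho\ge st\}$}.$$
Now we apply Lemma \ref{lem-use} (i) to $u_j/(4c_1)$ on $B_t(y)$, for each $y\in K_j(\tau_0)$.

\emph{Step 4. Comparison.} Fix $0<\tau<d_V(z)^2$, and let $t$ be given by Step 2. Cover $K_j(\tau)$ by a bounded number of balls of radius $t/2$ centered in it, and add up the functions of Lemma \ref{lem-use} (ii). For large $j$ we obtain $\Psi_j\in C^2(M_j)$ with
$$0\le\Psi_j\le C_\tau,\qquad\cM^-(D^2\Psi_j)\ge\rho^{-1-\gamma}-C_\tau\quad\mbox{on $K_j(\tau)$},$$
where $C_\tau$ does not depend on $j$. Let $0<\e<c_1\sigma\lambda/(32C_\tau)$ and $P_j:=\frac{c_1}2\psi_j+\e\Psi_j$. By \eqref{eq-psi}, for large $j$,
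$$\cM^-(D^2P_j)>\frac\e2\rho^{-1-\gamma}\ge\cM^-(D^2u_j)\quad\mbox{on $K_j(\tau)$}.$$
Thus the minimum of $u_j-P_j$ over $K_j(\tau)$ is attained at a point where $q_j=\tau$ or $d(x_j,\cdot)=1$. In the first case, $\psi_j\le\tau^{\sigma/2}$ at that point. In the second case, either $\psi_j\le0$ there, or $q_j\ge\eta^{2/\sigma}b_j\ge\tau_0$ and then $u_j\ge c_1\ge\frac{c_1}2\psi_j$ by Step 3. In all cases, the minimum is at least $-\tau^{\sigma/2}-\e C_\tau$. Since $z_j\in K_j(\tau)$ for large $j$,
$$u_j(z_j)\ge\frac{c_1}2\psi_j(z_j)-\tau^{\sigma/2}-\e C_\tau.$$
Letting $j\to\infty$, then $\e\to0$, and finally $\tau\to0$, we obtain the lemma with $c_X=c_1/2$.
\end{proof}

\begin{prop}\label{prop-adm}
Every $\theta>0$ is admissible.
\end{prop}

\begin{proof}
Suppose that $\theta_*>0$.

\emph{Step 1. Blow-up.} For $j\ge2$, the number $(1-1/j)\theta_*$ is not admissible. So there are pointed manifolds $(M_j,x_j)$ with
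$$|\Ric|\le j^{-4},\qquad\Theta(x_j,j)\ge(1-1/j)\theta_*,$$
such that $B_1(x_j)$ carries no $j^3$-barrier. Let $j$ be large. Then $M_j\ne B_2(x_j)$ by Bishop's inequality. Also $\rho(x_j)<100$, since otherwise Lemma \ref{lem-local} (ii) with $r=1$ and $f=1$ would provide a barrier. Thus $\rho\le102$ on $B_2(x_j)$.

Choose a connected smooth domain $\Omega_j$ with $B_1(x_j)\subset\Omega_j\Subset B_2(x_j)$. Choose a smooth function $f_j$ with $\rho_1^{-1-\gamma}\le f_j\le C\rho^{-1-\gamma}$ on $\overline\Omega_j$, where $C$ is an absolute constant, and let $w_j$ be the corresponding solution in Lemma \ref{lem-dirichlet}. Since $\max w_j-w_j$ is not a $j^3$-barrier, we have $\max w_j>j^3$. The function $W_j:=\chi(w_j)/j$ has compact support in $\Omega_j$, and we extend it by zero. By \eqref{eq-chain},
$$\cM^+(D^2W_j)\ge-\frac Cj\rho^{-1-\gamma}\quad\mbox{on $M_j$},\qquad\max W_j>j.$$
It follows that $W_j+\min\{\rho,j\}^{1-\gamma}$ attains its maximum over $M_j$ at a point $y_j\in\Omega_j$. Put $s_j:=\rho(y_j)\le102$ and
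$$u_j:=1+s_j^{\gamma-1}\big(W_j(y_j)-W_j\big).$$
From now on $M_j$ carries the rescaled metric $s_j^{-2}g_j$. In this metric, $\rho(y_j)=1$ and
\begin{equation}\label{eq-uj}
u_j(y_j)=1,\qquad u_j\ge\min\{\rho,j/102\}^{1-\gamma},\qquad\cM^-(D^2u_j)\le\frac Cj\rho^{-1-\gamma}.
\end{equation}
Moreover, $\sup_{M_j}|\Ric|\to0$, and the Bishop--Gromov inequality gives $\liminf_j\Theta(y_j,r)\ge\theta_*$ for every $r>0$. After passing to a subsequence, $(M_j,y_j)$ converges to a space $X_0$ with $\theta_\infty:=\Theta_{X_0}(\infty)\ge\theta_*$.

\emph{Step 2. Blow-down.} Let $c$ be the constant of Lemma \ref{lem-geom} (i) for $\kappa=1$ and $v=\omega_n\theta_*/2$. For $r\ge1$ put
$$G_j(r):=B_r(y_j)\cap\{\rho\ge cr\},\qquad m_j(r):=\inf_{G_j(r)}u_j.$$
For fixed $r$ and large $j$, that lemma shows that $G_j(r)$ contains a ball $B_{cr}(p)$ with $\rho(p)\ge2cr$. By \eqref{eq-uj} and Lemma \ref{lem-chain} at scale $r$, with $z=p$ and $z'=y_j$,
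$$(cr)^{1-\gamma}\le m_j(r)\le C_r\quad\mbox{for large $j$}.$$
Passing to a subsequence, we may assume that $m_j(2^a)\to m(a)\in(0,\infty)$ for each integer $a\ge0$. Let $\sigma':=1-\frac54\gamma$, so that $\sigma<\sigma'<1-\gamma$. Then $2^{-a\sigma'}m(a)\to\infty$. Let $a_i$ minimize this quantity over $a\ge i$. Then $a_i\to\infty$ and
$$m(a_i+l)\ge2^{l\sigma'}m(a_i)\quad\mbox{for all $l\ge0$}.$$

Let $\hat M_i$ be $M_{j_i}$ with its metric multiplied by $4^{-a_i}$, and put $\hat y_i:=y_{j_i}$ and $\hat u_i:=u_{j_i}/m(a_i)$. Define $\hat G_i$ and $\hat m_i$ from these data as above. If $j_i$ increases fast enough, then on $\hat M_i$ we have
$$\sup|\Ric|\to0,\qquad\Theta(\hat y_i,r)\to\theta_\infty\ \mbox{ for all $r>0$},\qquad\cM^-(D^2\hat u_i)\le o(1)\rho^{-1-\gamma},$$
and
\begin{equation}\label{eq-growth}
\hat m_i(1)\to1,\qquad\liminf_{i\to\infty}\hat m_i(2^l)\ge2^{l\sigma'}\quad\mbox{for each $l\ge1$}.
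\end{equation}
By Theorem \ref{thm-limit}, a subsequence of $(\hat M_i,\hat y_i)$ converges to a cone $(X,o)$ with $\Theta_X(\infty)=\theta_\infty\ge\theta_*$. Since $\rho(\hat y_i)=2^{-a_i}\to0$, we have $o\in\Sigma$ and hence $V\subset\Sigma$.

\emph{Step 3. Contradiction.} Choose $z_i\in\hat G_i(1)$ with $\hat u_i(z_i)\to1$. We may assume that $z_i\to z$. Then $d_o(z)\le1$. Also $d_V(z)\ge c$, because $\rho$ is $1$-Lipschitz, $\rho(z_i)\ge c$, and $\rho$ tends to zero along sequences converging to points of $V$. With $\eta$ as in Lemma \ref{lem-cone}, we get
$$d_V(z)^\sigma-\eta\,d_o(z)^\sigma\ge c^\sigma/2.$$

Fix $l\ge1$ and view $\hat M_i$ at scale $2^l$. Since $X$ is a cone, these manifolds again converge to $(X,o)$, and $z_i$ now converges to the dilated point $2^{-l}z$. By \eqref{eq-growth} and Lemma \ref{lem-geom} (i), the functions $2^{1-l\sigma'}\hat u_i$ satisfy the hypotheses of Lemma \ref{lem-cone} for large $i$. Therefore
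$$2^{1-l\sigma'}\ge c_X2^{-l\sigma}c^\sigma/2.$$
The constant $c_X$ does not depend on $l$, and $\sigma'>\sigma$. This is impossible for large $l$.
\end{proof}

\begin{thm}[Existence of barriers]\label{thm-barrier}
Assume \eqref{eq-geom}. There are $t_0\in(0,1)$ and $N>0$, depending only on $n,\lambda,\Lambda,\kappa$ and $v$, such that every ball $B_t(x)$ with $x\in B_{2R}(x_0)$ and $0<t\le t_0R$ carries an $N$-barrier.
\end{thm}

\begin{proof}
By the Bishop--Gromov inequality, there is $\theta=\theta(n,\kappa,v)>0$ such that $\Theta(x,r)\ge\theta$ for $x\in B_{2R}(x_0)$ and $r\le R$. This $\theta$ is admissible, say with constants $\delta$ and $N$. We choose $t_0\le\delta$ with $\kappa t_0^2\le\delta^4$ and use the definition of admissibility at scale $t$.
\end{proof}

\subsection{ABP type estimate}

A cut-off of the Euclidean solution with an $L^n$ source produces an error of order exactly $1/\rho$. The barrier thus allows us to treat $L^n$ sources.

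\begin{lemma}\label{lem-abp}
Assume that $B_t(x)$ carries an $N$-barrier, and let $f\ge0$ be continuous on $\overline B_{2t}(x)$. There is $P\in C^2(B_t(x))$ such that
$$\cM^-(D^2P)\ge f,\qquad0\le P\le Ct\|f\|_{L^n(B_{2t}(x))},$$
where $C$ depends only on $n,\lambda,\Lambda$ and $N$.
\end{lemma}

\begin{proof}
We may assume that $t=1$ and $H:=\|f\|_{L^n(B_2(x))}>0$. Replacing $f$ by a slightly larger function, we may also assume that it is smooth. Consider the balls $B_{r_i}(z_i)$ of Lemma \ref{lem-cover} which meet $B_1(x)$. By Lemma \ref{lem-local} (ii), there are functions $w_i$ on $B_{2r_i}(z_i)$ with $\cM^-(D^2w_i)=f$ and $0\le w_i\le N_i:=Cr_iH$. The function
$$P_i:=N_i\,\chi(w_i/N_i+2\zeta_i)$$
has compact support in $B_{2r_i}(z_i)$ and satisfies $0\le P_i\le2N_i$. By \eqref{eq-chain},
$$\cM^-(D^2P_i)\ge f\,\one_{B_{r_i}(z_i)}-CHr_i^{-1}\one_{B_{2r_i}(z_i)}.$$
Since the overlap is bounded, we have $\sum_iP_i\le CH$ and
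$$\cM^-\Big(D^2\sum_iP_i\Big)\ge f-C_1H\rho_1^{-1}\quad\mbox{in $B_1(x)$}.$$
If $\Phi$ is the barrier, then $P:=\sum_iP_i+C_1H\Phi$ has the required properties.
\end{proof}

\subsection{Proof of the Harnack inequality and the regularity estimates}

We normalize $R=1$. Constants in this subsection depend only on $n,\lambda,\Lambda,\kappa$ and $v$. By the Bishop--Gromov inequality, all balls of radius at most $1$ centered in $B_2(x_0)$ satisfy \eqref{eq-geom} with uniform constants.

We may assume that $f$ is continuous and nonnegative. For $u\in\overline\cS(f)$ we replace it by $(\cM^-(D^2u))^+$, and for $u\in\cS^*(f)$ by the larger of $(\cM^-(D^2u))^+$ and $(\cM^+(D^2u))^-$. Put
$$H:=\|f\|_{L^n(B_2(x_0))},\qquad r_0:=t_0/50.$$
Let $B_{r_i}(z_i)$ be those balls of Lemma \ref{lem-cover}, for $t=r_0$, which meet $B_1(x_0)$. Cover $B_{3/2}(x_0)$ by a bounded number of balls of radius $r_0/2$. Then Theorem \ref{thm-barrier} and Lemma \ref{lem-use} (iii) give
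\begin{equation}\label{eq-sum}
\sum_ir_i^{-1}|B_{r_i}(z_i)|\le C\int_{B_{3/2}(x_0)}\rho_{r_0}^{-1}\le C.
\end{equation}

\begin{lemma}\label{lem-growth}
There are $\beta,C>0$ such that if $u\in\overline\cS(f)$ and $u\ge0$ in $B_2(x_0)$, then
$$\inf_{B_r(y)}u\le Cr^{-\beta}\Big\{\inf_{B_1(x_0)}u+H\Big\}\quad\mbox{for $y\in B_{3/2}(x_0)$ and $0<r\le r_0$}.$$
\end{lemma}

\begin{proof}
We first show that, for such $y$ and $r$,
\begin{equation}\label{eq-double}
\inf_{B_r(y)}u\le C\Big\{\inf_{B_{2r}(y)}u+H\Big\}.
\end{equation}
Let $P$ be given by Lemma \ref{lem-abp} on $B_{9r}(y)$, and put $\tilde u:=u+\sup P-P$. Then
$$\cM^-(D^2\tilde u)\le0,\qquad u\le\tilde u\le u+CH\quad\mbox{in $B_{9r}(y)$}.$$
Let $\mu:=\inf_{B_r(y)}u$, which we may assume to be positive. By Lemma \ref{lem-geom} (i), $B_r(y)$ contains a ball $B_{cr}(z)$ with $\rho(z)\ge2cr$, and $\tilde u\ge\mu$ on it. Let $s$ be the constant of Lemma \ref{lem-use} for the $N$ of Theorem \ref{thm-barrier}. Lemma \ref{lem-chain} at scale $3r$ gives $\tilde u\ge c'\mu$ on $B_{3r}(y)\cap\{\rho\ge sr\}$, for a uniform $c'>0$. For each $x\in B_{2r}(y)$, we apply Lemma \ref{lem-use} (i) on $B_r(x)$ and obtain $\tilde u(x)\ge c'\mu/4$. This proves \eqref{eq-double}.

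Iterating \eqref{eq-double} gives $\inf_{B_r(y)}u\le Cr^{-\beta}\{\inf_{B_{r_0}(y)}u+H\}$. Also, \eqref{eq-double} implies that $\inf_{B_{r_0}(y)}u\le C\{\inf_{B_{r_0}(y')}u+H\}$ when $d(y,y')\le r_0$. Any two points of $B_{3/2}(x_0)$ are joined by a bounded number of such steps along geodesics through $x_0$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-harnack}]
(i) Let $p:=\min\{p_0,1/\beta\}$. By Lemma \ref{lem-local} (i) and Lemma \ref{lem-growth},
$$\int_{B_{r_i}(z_i)}u^p\le Cr_i^{-1}|B_{r_i}(z_i)|\Big\{\inf_{B_1(x_0)}u+H\Big\}^p.$$
We sum over $i$ and use \eqref{eq-sum}.

(ii) First let $u\in\cS^*(f)$ have any sign, and let $y\in B_{3/2}(x_0)$ and $r\le1/4$. Applying (i) to $\sup_{B_{2r}(y)}u-u$ and to $u-\inf_{B_{2r}(y)}u$, we obtain
$$\osc_{B_r(y)}u\le(1-c)\osc_{B_{2r}(y)}u+CrH$$
for a uniform $c>0$. By iteration, there is $\alpha>0$ such that
\begin{equation}\label{eq-holder}
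\osc_{B_{\tau r}(y)}u\le C\tau^\alpha\Big\{\osc_{B_r(y)}u+rH\Big\}\quad\mbox{for $0<\tau\le1$ and $0<r\le1/2$}.
\end{equation}

Now let $u\ge0$ and $e:=\frac32-d(x_0,\cdot)$. Let $y\in B_{3/2}(x_0)$ be a maximum point of $e^\beta u$ in this ball, and put $r:=r_0e(y)/2$. Then $u\le2^\beta u(y)$ on $B_r(y)$. By \eqref{eq-holder}, there is a uniform $\tau\in(0,1)$ such that the oscillation of $u$ on $B_{\tau r}(y)$ is at most $u(y)/2+CH$. Hence, by Lemma \ref{lem-growth},
$$u(y)\le2\inf_{B_{\tau r}(y)}u+CH\le Ce(y)^{-\beta}\Big\{\inf_{B_1(x_0)}u+H\Big\}.$$
This bounds the maximum of $e^\beta u$. Since $e\ge1/2$ on $B_1(x_0)$, (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-reg}]
(i) We may assume that $\sup_{\p\Omega}u=0$ and, after multiplying $u$ and $f$ by a constant, that $\sup_\Omega u=3$. The function $\chi(u)$ has compact support in $\Omega$, and we extend it by zero. Then $w:=\chi(3)-\chi(u)$ is nonnegative on $M$ and vanishes at a point of $B_1(x_0)$. By \eqref{eq-chain}, it belongs to $\overline\cS(|f|\one_\Omega)$. Since $M\ne B_2(x_0)$, the set $B_2(x_0)\setminus B_1(x_0)$ contains a ball of radius $1/2$, on which $w=\chi(3)\ge1$. Theorem \ref{thm-harnack} (i) with radius $2$ now gives $1\le C\|f\|_{L^n(\Omega)}$, as required.

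(ii) The H\"older estimate follows from \eqref{eq-holder}. Since $\ve\le1/2$, Lemma \ref{lem-local} (iii) gives
$$\int_{B_{r_i}(z_i)}|\D u|^\ve+|D^2u|^\ve\le Cr_i^{-1}|B_{r_i}(z_i)|\big\{\|u\|_{L^\infty(B_2(x_0))}+H\big\}^\ve.$$
Summing over $i$ and using \eqref{eq-sum} completes the proof.
\end{proof}

\begin{remark}\label{rmk-collapse}
Theorem \ref{thm-harnack} (i) is false without the volume assumption, even when $\Ric=0$. Let $Z$ be the complement of a smooth cubic in $\mathbb{CP}^2$, with the complete Ricci-flat metric of Tian and Yau \cite{TY}. By \cite[Section 3]{HSVZ}, its end is asymptotic to
$$dr^2+r^{2/3}g_{T^2}+r^{-2/3}\vartheta^2,$$
with errors which decay faster than any power of $r$, together with their derivatives. Here $\vartheta$ is a constant multiple of a connection form on a circle bundle over a flat torus. The Hessian of $r^3$ therefore has eigenvalues $r(6,1,1,-1)+o(r)$, so that
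$$\cM^-(D^2r^3)=r\,(8\lambda-\Lambda+o(1)).$$
Let $\Lambda>8\lambda$, and extend $r^3$ to a smooth positive function $W$ on $Z$. Then $\cM^-(D^2W)\le2\Lambda C_0$ on $Z$ for some $C_0>0$. On $M=Z\times\R$, with $x_0\in Z\times\{0\}$, the function
$$u(z,t):=W(z)+C_0(4R^2-t^2)$$
is nonnegative in $B_{2R}(x_0)$ and belongs to $\overline\cS(0)$. For large $R$ we have $u(x_0)\le CR^2$, whereas $u\ge cR^3$ on a ball of radius $R/4$ contained in $B_R(x_0)$. By volume doubling, the inequality in Theorem \ref{thm-harnack} (i) fails as $R\to\infty$, for every choice of $p$ and $C$.
\end{remark}

\begin{thebibliography}{HSVZ}

\bibitem[An]{An} M. T. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990), 429--445.

\bibitem[BG]{BG} E. Bombieri and E. Giusti, \emph{Harnack's inequality for elliptic differential equations on minimal surfaces}, Invent. Math. 15 (1972), 24--46.

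\bibitem[Ca]{Ca} X. Cabr\'e, \emph{Nondivergent elliptic equations on manifolds with nonnegative curvature}, Comm. Pure Appl. Math. 50 (1997), 623--665.

\bibitem[CC]{CC} L. A. Caffarelli and X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc. Colloq. Publ. 43, 1995.

\bibitem[Ch]{Ch} J. Cheeger, \emph{Degeneration of Riemannian metrics under Ricci curvature bounds}, Lezioni Fermiane, Scuola Normale Superiore, Pisa, 2001.

\bibitem[ChC0]{ChC0} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996), 189--237.

\bibitem[ChC1]{ChC1} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997), 406--480.

\bibitem[ChC2]{ChC2} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. II}, J. Differential Geom. 54 (2000), 13--35.

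\bibitem[CJN]{CJN} J. Cheeger, W. Jiang and A. Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. 193 (2021), 407--538.

\bibitem[ChN1]{ChN1} J. Cheeger and A. Naber, \emph{Lower bounds on Ricci curvature and quantitative behavior of singular sets}, Invent. Math. 191 (2013), 321--339.

\bibitem[ChN2]{ChN2} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015), 1093--1165.

\bibitem[Co]{Co} T. H. Colding, \emph{Ricci curvature and volume convergence}, Ann. of Math. 145 (1997), 477--501.

\bibitem[CoN]{CoN} T. H. Colding and A. Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. 176 (2012), 1173--1229.

\bibitem[GT]{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

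\bibitem[Gr]{Gr} A. Grigor'yan, \emph{The heat equation on noncompact Riemannian manifolds}, Mat. Sb. 182 (1991), 55--87.

\bibitem[HSVZ]{HSVZ} H.-J. Hein, S. Sun, J. Viaclovsky and R. Zhang, \emph{Nilpotent structures and collapsing Ricci-flat metrics on the K3 surface}, J. Amer. Math. Soc. 35 (2022), 123--209.

\bibitem[JL]{JL} T. Jeffres and X. Li, \emph{Li--Yau and Harnack estimates for nonlinear parabolic equations}, arXiv:2610.09009.

\bibitem[K]{K} Seick Kim, \emph{Harnack inequality for nondivergent elliptic operators on Riemannian manifolds}, Pacific J. Math. 213 (2004), 281--293.

\bibitem[K1]{K1} Soojung Kim, \emph{Second derivative estimates for uniformly elliptic operators on Riemannian manifolds}, arXiv:1404.5036.

\bibitem[K2]{K2} Soojung Kim, \emph{Harnack inequality for degenerate and singular operators of $p$-Laplacian type on Riemannian manifolds}, arXiv:1503.09032.

\bibitem[KKL]{KKL} Seick Kim, Soojung Kim and K.-A. Lee, \emph{Harnack inequality for nondivergent parabolic operators on Riemannian manifolds}, Calc. Var. Partial Differential Equations 49 (2014), 669--706.

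\bibitem[KL]{KL} Soojung Kim and K.-A. Lee, \emph{Parabolic Harnack inequality of viscosity solutions on Riemannian manifolds}, J. Funct. Anal. 267 (2014), 2152--2198.

\bibitem[KS]{KS} N. V. Krylov and M. V. Safonov, \emph{A property of the solutions of parabolic equations with measurable coefficients}, Izv. Akad. Nauk SSSR Ser. Mat. 44 (1980), 161--175.

\bibitem[Li]{Li} Y. Li, \emph{A new complete Calabi--Yau metric on $\mathbb C^3$}, Invent. Math. 217 (2019), 1--34.

\bibitem[L]{L} F.-H. Lin, \emph{Second derivative $L^p$-estimates for elliptic equations of nondivergent type}, Proc. Amer. Math. Soc. 96 (1986), 447--451.

\bibitem[SC]{SC} L. Saloff-Coste, \emph{Uniformly elliptic operators on Riemannian manifolds}, J. Differential Geom. 36 (1992), 417--450.

\bibitem[Sz]{Sz} G. Sz\'ekelyhidi, \emph{Degenerations of $\mathbb C^n$ and Calabi--Yau metrics}, Duke Math. J. 168 (2019), 2651--2700.

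\bibitem[TY]{TY} G. Tian and S.-T. Yau, \emph{Complete K\"ahler manifolds with zero Ricci curvature. I}, J. Amer. Math. Soc. 3 (1990), 579--609.

\bibitem[WZ]{WZ} Y. Wang and X. Zhang, \emph{An Alexandroff--Bakelman--Pucci estimate on Riemannian manifolds}, Adv. Math. 232 (2013), 499--512.

\bibitem[Y]{Y} S.-T. Yau, \emph{Harmonic functions on complete Riemannian manifolds}, Comm. Pure Appl. Math. 28 (1975), 201--228.

\end{thebibliography}

\end{document}
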